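\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\FF}{\mathbf F}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\KK}{\mathbf K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\hh}{\mathfrak h}
\newcommand{\wh}{\widehat}
\newcommand{\ove}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
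\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\rk}{rk}

\title{On the profinite rigidity of cubulated hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Ga$ be an infinite cubulated hyperbolic group that does not virtually split over a virtually cyclic subgroup. We show that every finitely generated residually finite group $G$ with $\wh G\cong\wh\Ga$ embeds in $\Ga$, and that the embedding induces the given isomorphism up to conjugation. In particular $G$ is virtually special, and $\Ga$ is profinitely rigid whenever it is subgroup separable.

We deduce that random groups at density less than $1/6$ are determined by their finite quotients among all finitely presented residually finite groups. One ingredient is that the profinite completion of a one-ended cubulated hyperbolic group is cohomologically one-ended. Together with the recent solution of the parafree conjecture, this also gives the profinite rigidity of free groups.
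\end{abstract}

\maketitle

\section{Introduction}

Most theorems that recover a group from its finite quotients assume that the competing group already has some geometry: a hierarchy, a cubulation or a discrete representation. We are interested in what remains true with no such assumption. Suppose that $\Ga$ is a hyperbolic group which is \emph{cubulated}, that is, it acts properly and cocompactly on a CAT(0) cube complex. Which finitely generated residually finite groups $G$ satisfy $\wh G\cong\wh\Ga$?

We call a hyperbolic group \emph{rigid} if it is infinite and none of its finite-index subgroups splits over a virtually cyclic (possibly finite) subgroup. By Bowditch \cite{Bow98}, this means that its boundary is a continuum without local cut points. This is the case, for example, if the boundary is a Menger curve, a Sierpi\'nski carpet or a sphere of dimension at least two. Our main result answers the question for all rigid $\Ga$.

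\begin{thmA}\label{main}
Let $\Ga$ be a rigid cubulated hyperbolic group, let $G$ be a finitely generated residually finite group and let $\phi\colon\wh G\to\wh\Ga$ be an isomorphism. Then $\phi(G)\leq g\Ga g^{-1}$ for some $g\in\wh\Ga$, and the coset $g\Ga$ is unique.
\end{thmA}

This is proven in Section \ref{mainsec}. A finitely generated subgroup $G\leq\Ga$ is a \emph{Grothendieck subgroup} if the inclusion induces an isomorphism $\wh G\to\wh\Ga$. So the finite genus of $\Ga$ consists exactly of its Grothendieck subgroups. One cannot conclude that $G\cong\Ga$ in general, because the Rips construction produces rigid examples with proper Grothendieck subgroups (Remark \ref{sharp}).

Reductions of this kind have been obtained for certain arithmetic lattices from the rigidity of their linear representations. This is how Bridson--McReynolds--Reid--Spitler \cite{BMRS} found profinitely rigid Kleinian groups; see \cite{LinII} for higher rank. The profinite completions of hyperbolic lattices are also studied by Liu \cite{Liu}, Xu \cite{Xu} and Hou \cite{Hou}. The groups of Theorem \ref{main} come with no preferred representation, and we work with their virtually free quotients instead.

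\subsection{Applications to profinite rigidity}

\begin{corA}\label{cor}
Let $\Ga$ and $G$ be as in Theorem \ref{main}.
\begin{itemize}
\item[(i)] The group $G$ virtually embeds in a right-angled Artin group, so it is linear over $\Z$. The finite genus of $\Ga$ is countable.
\item[(ii)] If $\Ga$ is LERF, then $G\cong\Ga$. That is, $\Ga$ is profinitely rigid.
\item[(iii)] If $G$ is cubulated and hyperbolic, then $\phi(G)$ is conjugate to $\Ga$. In particular, $\Out(\Ga)\to\Out(\wh\Ga)$ is an isomorphism.
\end{itemize}
\end{corA}

Part (ii) covers all closed hyperbolic three-manifold groups \cite{Ago13} and all rigid locally quasi-convex cubulated groups. As for part (i), neither linearity nor embeddability in a right-angled Artin group is a profinite property in general \cite{Jan26}. In dimension two we can dispense with subgroup separability.

\begin{thmA}\label{random}
Let $\Ga$ be a rigid hyperbolic group of virtual cohomological dimension two that acts properly and cocompactly on a CAT(0) cube complex with virtually free hyperplane stabilisers. Then every finitely presented residually finite group $G$ with $\wh G\cong\wh\Ga$ is isomorphic to $\Ga$.

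This applies to all rigid $C'(1/6)$ groups and, with probability tending to one, to random groups at any density $0<d<1/6$.
\end{thmA}

Both statements are proven in Section \ref{appsec}. The first step towards Theorem \ref{main} does not require rigidity.

\begin{thmA}\label{ends}
Let $H$ be a one-ended cubulated hyperbolic group. Then $H^1(H;\mathbb F_2[[\wh H]])=0$.
\end{thmA}

The closest earlier result is due to Jaikin-Zapirain--Souza--Zalesski \cite{JSZ}, who detect free products profinitely among LERF graphs of virtually free groups with virtually cyclic edge groups. Theorem \ref{ends} bears on Remeslennikov's conjecture that free groups are profinitely rigid. The conjecture was confirmed within limit groups by Wilton \cite{Wil18}, within a class of groups with an abelian hierarchy by Morales \cite{Mor}, and within doubles of free groups by Wang \cite{Wan26}. Ionin--Ivanov--Kuzminskiy--Mikhailov \cite{IIKM} recently proved that finitely generated parafree groups are hyperbolic and virtually compact special, so we obtain the following by-product.

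\begin{corA}\label{rem}
Finitely generated free groups are profinitely rigid.
\end{corA}

Apart from this case, we do not treat groups that split over cyclic subgroups. In particular, closed surface groups are not covered. For such groups, profinite Dehn twists show that Theorem \ref{main} cannot hold for every $\phi$.

\begin{question}
Let $\Ga$ be any torsion-free cubulated hyperbolic group. Is every group in its finite genus isomorphic to a Grothendieck subgroup of $\Ga$?
\end{question}

\subsection{Organisation of the paper}
Section \ref{prelim} collects the results that we quote, including those from the preprints \cite{IIKM,Lin1,Lin2}. In Section \ref{endsec} we prove Theorem \ref{ends} and Corollary \ref{rem}. In Section \ref{geom} we show that a rigid $\Ga$ virtually has many splittings with one-ended vertex groups. Making those vertex groups finite gives virtually free quotients $V$. Section \ref{vfree} is the heart of the paper: using Smith theory and Theorem \ref{ends}, we show that the image of $G$ in $\wh V$ is a conjugate of $V$. We pass to the limit over $V$ in Section \ref{limit}, and combine the different splittings in Section \ref{mainsec}. Section \ref{appsec} contains the applications.

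\section{Cubulated groups, trees and free pro-$2$ groups}\label{prelim}

\begin{notation}
We write $k=\mathbb F_2$, and $C(\Omega)$ for the continuous functions from a profinite space $\Omega$ to $k$. A \emph{twin} of a residually finite group $\Ga$ is a finitely generated subgroup $G\leq\wh\Ga$ such that $\wh G\to\wh\Ga$ is an isomorphism. If $U\leq\Ga$ has finite index, then $G\cap\wh U$ is a twin of $U$.

Groups act on trees without inversions. We call an action on a tree \emph{malnormal} if the stabilisers of any two distinct edges intersect trivially.
\end{notation}

\subsection{Cubulated groups}
A hyperbolic group is cubulated if and only if it is virtually compact special \cite{Ago13}, \cite[Lemma 7.14]{Wis21}, and this holds if it has a quasi-convex hierarchy \cite[Theorem 13.3]{Wis21}. With the combination theorem \cite{BF92}, it follows that a finite malnormal graph of cubulated hyperbolic groups with quasi-convex edge groups is cubulated and hyperbolic.

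In a cubulated hyperbolic group, quasi-convex subgroups are cubulated and separable, and so they inherit their full profinite topology \cite{HW08}. Their double cosets are separable \cite{Min06}. The closure of a malnormal quasi-convex subgroup is malnormal in the profinite completion \cite[Theorem 3.3]{WZ17}.

\begin{lem}\label{disjoint}
Let a torsion-free cubulated hyperbolic group $H$ act cocompactly and malnormally on a tree, with quasi-convex edge stabilisers $C_e$. Fix finitely many pairs of edges $e\neq e'$. Then every finite-index subgroup $N_0\unlhd H$ contains a finite-index $N\unlhd H$ such that $C_eN\cap C_{e'}N=N$ for these pairs.
\end{lem}

\begin{proof}
The edge groups form a malnormal family. Consider long Dehn fillings $H\to H'$ along finite-index subgroups of the $C_e$ that lie in $N_0$. By the malnormal special quotient theorem \cite{Wis21,AGM16}, $H'$ is residually finite. So it suffices to check that the finite images of $C_e$ and $C_{e'}$ meet trivially in $H'$.

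The cusped spaces of long fillings are uniformly hyperbolic \cite[Section 2]{AGM09}. An element lying in both images preserves two distinct horoballs at bounded distance from the identity, so it moves the identity a uniformly bounded amount. Hence it is the image of an element $h$ of a fixed finite subset of $H$. For long fillings, the separability of $C_e$ and $C_{e'}$ forces $h\in C_e\cap C_{e'}=1$.
\end{proof}

\subsection{Trees}
We use the theory of Rips and Sela in the following standard form.

\begin{prop}\label{rips}
Let $H$ be a torsion-free group, not virtually abelian, with a finite generating set $\mathcal S$. Let $H$ act on simplicial trees $T_j$. Suppose that there is $\kappa$ such that each $1\neq h\in H$ fixes no segment of length $\kappa$ in $T_j$ for all large $j$. Put $d_j=\min_x\max_{s\in\mathcal S}d(x,sx)$.
\begin{itemize}
\item[(a)] If $d_j\to\infty$, then $H$ splits over a soluble subgroup.
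\item[(b)] If $H$ is one-ended and hyperbolic, and no $d_j$ can be decreased by precomposing the action with an automorphism, then $(d_j)$ is bounded.
\end{itemize}
\end{prop}

Indeed, if $d_j\to\infty$, the rescaled trees subconverge to a non-trivial action on an $\mathbb R$-tree. As in \cite{Sel97}, the hypothesis makes the stabilisers of arcs abelian, and those of tripods and of unstable arcs trivial. Then (a) is \cite[Corollary 5.2]{Gui08}, and (b) is the shortening argument \cite{RS94,Sel97}.

For profinite trees we refer to \cite[Chapters 2 and 4]{Rib17}. A splitting with Bass--Serre tree $T$, whose vertex and edge groups are separable and inherit their full profinite topology, gives a profinite tree $\wh T$ acted on by the profinite completion. We need three facts about actions on profinite trees.
\begin{itemize}
\item[(T1)] A finite group fixes a vertex.
\item[(T2)] A non-empty fixed set is a profinite subtree. The same is true for a finite $2$-group acting on a pro-$2$ tree.
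\item[(T3)] If $g$ fixes a vertex, then every geodesic $[x,gx]$ contains a vertex fixed by $g$.
\end{itemize}
For (T3), the $\ove{\langle g\rangle}$-translates of $[x,gx]$ form an invariant subtree. It contains a minimal invariant subtree, and a minimal invariant subtree with more than one point is unique.

We write $d(x,y)$ for the length of the shortest finite edge path from $x$ to $y$, if there is one. A \emph{path component} of $\wh T$ is a maximal subgraph whose vertices are at finite distance from each other. It is an ordinary tree.

\subsection{Abstract subgroups of free pro-$2$ groups}
The next statement is essentially contained in \cite{IIKM}. Part of their argument is written for the pronilpotent completion, where abelian subgroups are cyclic, so we go through it in the form that we need.

\begin{prop}\label{iikm}
Let $L$ be a finitely generated dense subgroup of a non-abelian free pro-$2$ group $\FF$. Let $\cA$ represent the conjugacy classes of non-cyclic maximal abelian subgroups of $L$.
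\begin{itemize}
\item[(a)] The set $\cA$ is finite, the pair $(L,\cA)$ has finite cohomological dimension, and $H^n(L,\cA;C(\FF))=0$ for $n\geq2$.
\item[(b)] If $\FF$ is the pro-$2$ completion of $L$, then $L$ is a cubulated hyperbolic group of cohomological dimension at most two, and $H_2(L;\Z)=0$.
\end{itemize}
\end{prop}

\begin{proof}
Maximal abelian subgroups of $L$ are malnormal and have procyclic closure. They embed in nilpotent quotients of $L$, so they are finitely generated. The ring $k[[\FF]]$ embeds in a division ring $\cD$, in which the division closure $\cD_J$ of $kJ$ is the Linnell division ring of $J$ for every $J\leq L$. Let $I_L$ be the augmentation ideal and let $d\colon L\to\cD_L\otimes_{kL}I_L$ be the derivation $d(g)=1\otimes(g-1)$. By \cite[Proposition 2.10]{JM}, if $A\leq L$ is maximal abelian then $I_L/kL\cdot I_A$ embeds in its extension of scalars to $\cD_L$. So if $u\neq1$ and $d(v)\in\cD_L\,d(u)$, then $u$ and $v$ commute.

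By \cite[Lemma 2.2]{IIKM}, applied to the coordinates of $d$ on a finite generating set, there is a finite-index subgroup $L'=K\rtimes\langle t\rangle$ with the following property. The coordinates over $\cD_{L'}$ of each $d(g)$ have Laurent expansions, both in $t$ and in $t^{-1}$, with coefficients in $kK$. These coordinates have a common right denominator in $\cD_K[t]$, say of degree $m$.

Let $\tau(z)$ consist of the terms of degree less than $m$ in the first expansion of $z$ and the terms of non-negative degree in the second. Then $\tau$ is left $\cD_K$-linear. Multiplying by the denominator and comparing degrees shows that it is injective on the span of $d(K)$. Now $\tau d$ is a derivation from $K$ to a free $kK$-module. By \cite[Corollary IV.2.8]{DD}, $K$ acts on a tree with trivial edge stabilisers such that $\tau d$ is inner on vertex stabilisers. On a vertex stabiliser, $(u-1)^{-1}d(u)$ is independent of $u\neq1$, so the stabiliser is abelian. Thus $K$ is a free product of abelian groups.

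Let $\Omega$ be the set of non-cyclic maximal abelian subgroups of $K$. It has finitely many $L'$-orbits, since $H_1(K;\Z)$ is a noetherian $\Z[t^{\pm1}]$-module. The finitely generated $kL'$-module $\Delta=\ker(k[\Omega\sqcup L']\to k)$ is free over $kK$. Hence it has projective dimension at most one. Also $\Tor_1^{kL'}(\cD_{L'},\Delta)=0$, because $\cD_{L'}$ is an Ore localisation of $\cD_K\otimes_{kK}kL'$. The kernel of a map from a finitely generated free module onto $\Delta$ is therefore projective of finite $\cD_{L'}$-dimension, and so it is finitely generated. It follows that $L$ is of type $\mathrm{FP}_\infty(k)$. As infinite abelian subgroups are $\cD$-acyclic, it also follows that $H_2(L,\cA;\cD)=H_2(L;\cD)=0$.

By \cite[Theorem C(ii)]{IIKM}, $H_n(L,\cA;-)=0$ for $n\geq3$. So the countable pair $(L,\cA)$ has cohomological dimension at most three. Moreover $\bigoplus_{A\in\cA}H_2(A;k)$ embeds in $H_2(L;k)$, so $\cA$ is finite. Lastly, $H_2(L,\cA;k[[\FF]])$ embeds in $H_2(L,\cA;\cD)=0$. The pair is of type $\mathrm{FP}_\infty(k)$, so Pontryagin duality gives (a).

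In the situation of (b), abelian subgroups of $L$ are cyclic by \cite[Theorem A]{Mor}, so $K$ is free. Non-cyclic finitely generated subgroups of $L$ have positive first $L^2$-Betti number \cite[Section 5]{Mor}, so none is the mapping torus of a non-trivial finitely generated free group. By Linton's theorems \cite[Corollary 1.2]{Lin1} and \cite[Corollary 1.5]{Lin2}, a finitely generated free-by-cyclic group with this property is hyperbolic and virtually compact special. The vanishing of $H_2(L;\Z)$ is \cite[Proposition 7.1]{IIKM}.
\end{proof}

\section{Ends and profinite completions}\label{endsec}

In this section we prove Theorem \ref{ends}. By Shapiro's lemma, $H^1(H;k[[\wh H]])$ is the inverse limit, under corestriction, of the finite groups $H^1(N;k)$ for $N\unlhd H$ of finite index. So we may assume that $H$ is torsion-free. We will later use the theorem in the following form: \emph{no non-zero class in $H^1(H;k)$ is a corestriction from every finite-index subgroup.}

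If $J\leq H$ is quasi-convex, then $k[[\wh H]]$ is a product of copies of $k[[\wh J]]$ as a $J$-module. Taking $J$ cyclic, we see that a non-trivial element of $H$ fixes no non-zero element of $k[[\wh H]]$.

\subsection{Graphs of free groups}
For a finitely presented right $kH$-module $M$, we write $\wh M=M\otimes_{kH}k[[\wh H]]$. This is the profinite completion of $M$. The next lemma is known (compare \cite[Section 5]{GJ23}), and its proof is a linear version of M. Hall's argument.

\begin{lem}\label{hall}
Let $V$ be finitely generated and virtually free. Finitely presented $kV$-modules are residually finite, and an injection between them induces an injection between their completions.
\end{lem}

\begin{proof}
For the first assertion we may assume that $V$ is free. Let $M_n\leq M$ be spanned by the translates of the generators by words of length at most $n$. Each basis element of $V$ induces a partial linear automorphism of $M_n$, which we extend to an automorphism. For large $n$, the resulting module satisfies the relations of $M$. So there is a homomorphism $M\to M_n$ that is the identity on $M_n$.

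For the second, let $M''\leq M'\leq M$ with $M'/M''$ finite. Then $M/M''$ is finitely presented, so $M'/M''$ embeds in a finite quotient of $M$.
\end{proof}

\begin{prop}\label{base}
Let $H$ be a one-ended group that acts cocompactly and malnormally on a tree $T$, with finitely generated free vertex and edge stabilisers. Then $H^1(H;k[[\wh H]])=0$.
\end{prop}

\begin{proof}
The group $H$ is cubulated and hyperbolic. Take the action to be minimal, so that the edge groups $C_e$ are non-trivial. Among all such actions, choose one that minimises the sum of $2\rk C_e-1$ over the orbits of edges.

Let $A$ be the stabiliser of a vertex $v$, and let $Y$ be a Cayley tree of $A$. For an edge $e$ at $v$, let $Y_e\subseteq Y$ be the minimal subtree of $C_e$. Each edge of $Y$ lies in finitely many $Y_e$, and the intersections $Y_e\cap Y_{e'}$ with $e\neq e'$ have diameter at most some $D$.

\begin{claim}\label{noleaf}
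A non-constant $f\in C(\partial A)$ is non-constant on $\partial C_e$ for at least two edges $e$ at $v$.
\end{claim}

Otherwise there is a clopen set $\emptyset\neq S\neq\partial A$ that splits no $\partial C_e$ with $e\neq e_0$. Put $C=C_{e_0}$. We first arrange that $S$ is nested with all its $A$-translates.

If some choice of $S$ splits no $\partial C_e$ at all, cone off every $Y_e$. The resulting graph has a finite edge cut with two infinite sides. Dunwoody's theorem \cite{Dun82} provides such a cut that is nested with its translates, and we use it to redefine $S$. If there is no such choice, cone off the $Y_e$ with $e\neq e_0$. The same theorem makes $S$ nested with its $C$-translates. For $a\in A\smallsetminus C$, intersect the side of $aS$ that misses $\partial C$ with the side of $S$ that misses $a\partial C$. The result splits no $\partial C_e$, so it is empty. Hence $S$ and $aS$ are nested too.

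The translates of $S$ are the edges of a non-trivial $A$-tree $Y'$ with trivial edge stabilisers. An edge on the axis of an element separates its two fixed points in $\partial A$. So $C_e$ is elliptic for $e\notin Ae_0$. The group $C$ is not elliptic, as otherwise $H$ would split freely, and the edges of its minimal subtree $Y'_C$ form the single orbit $CS$.

Build a graph of spaces for $H$, modelling the space for $A$ on $A\backslash Y'$ and the space for $C$ on $C\backslash Y'_C$. The cylinder over the unique edge of $C\backslash Y'_C$ is a square with a free face, and we collapse it. This is a simplification in the sense of Diao--Feighn \cite{DF05}. It replaces $A$ by the vertex groups of $Y'$, and $C$ by those of $Y'_C$. The new splitting is malnormal. Since $C=C_1*C_2$ or $C=C_1*\Z$, its minimal subtree has smaller complexity. This contradiction proves the claim.

\smallskip
Put $E_v=H^1(A;kA)=C(\partial A)/k$ and $E_e=H^1(C_e;kC_e)=C(\partial C_e)/k$. These are finitely presented modules. For $N\unlhd H$ of finite index, let $E_e^N$ be the finite module of $(C_e\cap N)$-coinvariants of $E_e$. The next step is an analogue of Greendlinger's lemma.

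\begin{claim}\label{green}
If $N$ is deep enough, then every non-zero $f\in E_v$ has non-zero image in $E_e^N$ for at least two edges $e$ at $v$.
\end{claim}

Say that $f$ has \emph{radius at most $r$ about} $o\in Y$ if it is constant on the ends beyond each vertex at distance $r$ from $o$. For an oriented edge $y$ of $Y$, let $\partial y$ be the set of ends to which it points. By Claim \ref{noleaf}, $y$ lies in some $Y_{e_0}$. Let $\mathcal F(y,e_0)$ be the space of functions supported in $\partial y$ that are constant on $\partial y\cap\partial C_e$ for every $e\neq e_0$. If such a function vanishes on the finitely many of these sets for which $y\subseteq Y_e$, then it is zero by Claim \ref{noleaf}. So $\mathcal F(y,e_0)$ is finite. There are finitely many orbits of pairs $(y,e_0)$, so all these functions have radius at most some $\ell$ about the end point of $y$.

Let $R=\ell+D+3$. By Lemma \ref{hall}, we can take $N$ so deep that, for functions of radius at most $R$ about any vertex, every non-zero restriction to an $E_e$ survives in $E_e^N$.

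Suppose that $f\neq0$ dies in $E_e^N$ for all $e\neq e_1$. Choose $o\in Y_{e_1}$, and let $n$ be minimal such that $f$ has radius at most $n$ about $o$. Then $n>R$ by Claim \ref{noleaf}. Choose $w$ at distance $n-1$ from $o$ beyond which $f$ is non-constant. Let $y'$ and $y$ be the edges of $[o,w]$ that end at distances $n-R$ and $n-\ell-1$ from $o$.

The function $f\cdot1_{\partial y'}$ has radius at most $R$ about the end point of $y'$. If $Y_e$ lies entirely beyond $y'$, then $e\neq e_1$, so $f$ is constant on $\partial C_e$ by the choice of $N$. Any other $Y_e$ with an end in $\partial y$ contains the segment from $y'$ to $y$. This segment is longer than $D$, so there is at most one such $e$. Hence $f\cdot1_{\partial y}$ lies in some $\mathcal F(y,e_0)$. But $w$ is at distance $\ell$ from the end point of $y$, so $f$ is constant beyond $w$. This contradiction proves the claim.

\smallskip
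Fix $N$ such that Claim \ref{green} holds at every vertex. Then $\rho_v\colon E_v\to\bigoplus_{e\ni v}E_e^N$ is injective, and each summand $E_e^N$ embeds in its cokernel. By Lemma \ref{hall}, the cokernel has a finite quotient $M_v$ in which all these summands embed. Choosing the $M_v$ equivariantly, we obtain a map of $kH$-modules
\[\sigma\colon\bigoplus_{e\in E(T)}E_e^N\longrightarrow\bigoplus_{v\in V(T)}M_v.\]
Let $N_1\leq N$ be any finite-index normal subgroup of $H$ whose vertex stabilisers act trivially on the $M_v$, and let $K$ be generated by those stabilisers. Then $H/K$ is virtually free. The $K$-coinvariants of $\sigma$ form the analogous map over the tree $K\backslash T$. That map is injective, as one sees at a leaf of the support of an element. By Lemma \ref{hall}, it stays injective after completion. Letting $N_1$ shrink, we conclude that $\wh\sigma$ is injective.

Finally, let $\La=k[[\wh H]]$ and $c\in H^1(H;\La)$. As $A$ is free, $H^1(A;\La)=E_v\otimes_{kA}\La$, and similarly for the edge groups. The restrictions of $c$ to the edge groups give an element of the domain of $\wh\sigma$. It lies in the kernel, because these restrictions extend to the vertex groups. So it is zero. By Lemma \ref{hall}, $\rho_v\otimes\La$ is injective, so $c$ vanishes on every vertex group. Since $\La^{C_e}=0$, the Mayer--Vietoris sequence gives $c=0$.
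\end{proof}

\subsection{The general case}
Let $H$ be torsion-free, cubulated and hyperbolic. A cocycle $c$ with values in a product of copies of $k[[\wh H]]$ defines an affine action of $H$ on that module. We call an element or a subgroup \emph{pinned} if it fixes a point, that is, if $c$ restricts to a coboundary on it. A non-trivial element fixes at most one point. So the normaliser of a non-trivial pinned subgroup is pinned.

\begin{lem}\label{step}
Suppose that $H$ is one-ended and acts cocompactly and malnormally on a tree $T$ with quasi-convex stabilisers. Suppose that each vertex group $A$ acts on a tree $Y_A$ with trivial edge stabilisers and pinned vertex stabilisers. Suppose also that an element of an edge group is elliptic on one side of the edge if and only if it is elliptic on the other. Then $H$ is pinned.
\end{lem}

\begin{proof}
Assume not. Pass to one coordinate of $c$ and then, by Shapiro's lemma, to a finite-index subgroup. In this way we may assume that $H$ is residually-$2$, that $c$ takes values in $k[[\wh H]]$, and that its augmentation $a\in H^1(H;k)$ is non-zero. We may also take $T$ and the $Y_A$ to be minimal, and choose the $Y_A$ equivariantly.

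Let $P_j$ be the terms of the lower $2$-central series of $H$. We will show that $H$ splits over a subgroup of $P_j$ for every $j$. This is absurd. Indeed, the $P_j$ are characteristic with trivial intersection, so by Proposition \ref{rips}(b) we can twist these splittings by automorphisms to have bounded displacement. A limit of them is then a non-trivial simplicial tree with trivial edge stabilisers.

Let $N\leq P_j$ be a finite-index normal subgroup of $H$. Let $K$ be generated by the groups $N\cap A_w$, where $A$ ranges over the vertex stabilisers of $T$ and $w$ over the vertices of $Y_A$.

\begin{claim}\label{fill}
For a suitable $N$, the group $N/K$ is a finite malnormal graph of finitely generated free groups.
\end{claim}

Let $Y_e\subseteq Y_A$ be the minimal subtree of an incident edge group $C_e$. Killing elliptic elements turns $N\cap C_e$ and $N\cap A$ into the fundamental groups of the two finite graphs in
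\[(N\cap C_e)\backslash Y_e\longrightarrow(N\cap A)\backslash Y_A.\]
By hypothesis, the quotient of $N\cap C_e$ is the same from both sides of $e$. So it suffices to make these maps immersions, and the off-diagonal components of their fibre products trees.

Each edge of $Y_A$ lies in finitely many $Y_e$. So there are finitely many orbits of pairs $e\neq e'$ such that $Y_e\cap Y_{e'}$ contains an edge, and by malnormality these intersections are finite trees. Take such a pair, or else $e=e'$, and a vertex $w\in Y_e\cap Y_{e'}$. There are finitely many orbits of such triples. Put $P=C_e\cap A_w$ and $P'=C_{e'}\cap A_w$. The elements of $A_w$ that take an edge in a given $P$-orbit of edges of $Y_e$ at $w$ into a given $P'$-orbit of edges of $Y_{e'}$ at $w$ form at most one double coset $P'gP$. By separability and Lemma \ref{disjoint}, we can choose $N$ to miss those of these finitely many double cosets that do not contain $1$, and to satisfy $C_eN\cap C_{e'}N=N$ for the pairs with $e\neq e'$.

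Suppose now that $n\in N\cap A_w$ takes an edge $y\subseteq Y_e$ at $w$ to an edge $y'\subseteq Y_{e'}$. Then $y=py_0$ and $y'=p'y_0$ for some edge $y_0$ of $Y_e\cap Y_{e'}$, with $p\in P$, $p'\in P'$ and $n=p'p^{-1}$. If $e=e'$, then $n\in P$, so the maps are immersions. If $e\neq e'$, then $p,p'\in N$. So the finite tree $Y_e\cap Y_{e'}$ is a covering space of its component of the fibre product, which is therefore a tree. Every off-diagonal component with an edge arises in this way. This proves the claim.

\smallskip
Put $H'=H/K$ and $\La'=k[[\wh{H'}]]$. Since the $A_w$ are pinned, $c$ descends to a cocycle $c'\colon H'\to\La'$ with augmentation $a$. By Dunwoody's accessibility theorem, $H'$ is a finite graph of finite and one-ended groups with finite edge groups. The class $c'$ vanishes on finite subgroups, since $\La'$ is free over them. If $O$ is a one-ended vertex group, then $O\cap(N/K)$ is a free factor of $N/K$. By Claim \ref{fill} and Proposition \ref{base}, it fixes a point of $\La'$. This point is unique, so $O$ fixes it too.

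By the Mayer--Vietoris sequence, $c'$ comes from $\bigoplus_E(\La')^E$, where $E$ ranges over the edge groups. The augmentation vanishes on $(\La')^E$ when $|E|$ is even. As $a\neq0$, some non-separating edge has $|E|$ odd. The preimage of this $E$ in $H$ lies in $P_j$, and $H$ splits over it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ends}]
After passing to a finite-index subgroup, $H$ has a hierarchy of malnormal splittings with quasi-convex stabilisers that ends in trivial groups. It is obtained by cutting along hyperplanes with wide collars, as in the first paragraph of the proof of Proposition \ref{admissible} below. Fix a cocycle $c\colon H\to k[[\wh H]]$. We prove by induction that every group $J$ of the hierarchy has the following property, which passes to subgroups.
\begin{itemize}
\item[(P)] $J$ acts on a tree with trivial edge stabilisers and pinned vertex stabilisers, in which all pinned elements are elliptic.
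\end{itemize}
For the one-ended group $H$, this says that $c$ is a coboundary.

Suppose that the vertex groups of $J$ satisfy (P). By Lemma \ref{step}, every one-ended quasi-convex subgroup of $J$ is pinned. Take the Grushko decomposition of $J$ relative to its pinned elements, and let $J_1$ be one of the relatively indecomposable factors. We must show that $J_1$ is pinned. If $J_1$ is cyclic, it contains a non-trivial pinned element and we are done.

Otherwise, let $Y$ be an absolute Grushko tree of $J_1$. Its vertex stabilisers are trivial or one-ended, so they are pinned. Chains of free factor systems in $J_1$ have bounded length, so $J_1$ is freely indecomposable relative to finitely many pinned elements $\gamma_1,\dots,\gamma_r$. We may discard those that are elliptic in $Y$, and assume that the rest generate pairwise non-conjugate maximal cyclic subgroups. If none remain, then $J_1$ is one-ended and hence pinned.

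If some remain, let $J^+$ be the double of $J_1$ along the $\langle\gamma_i\rangle$. It is cubulated and hyperbolic, and it is one-ended by \cite[Theorem 18]{Wil12}. View $c|_{J_1}$ as taking values in a product of copies of $k[[\wh{J_1}]]$, which is a direct summand of the $J_1$-module $k[[\wh{J^+}]]$. As the $\gamma_i$ are pinned, this class extends to $J^+$ by zero on the second copy of $J_1$. Lemma \ref{step}, with the tree $Y$ on both sides, shows that $J^+$ is pinned. Hence so is $J_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rem}]
Let $G$ be finitely generated and residually finite, with free profinite completion. By \cite[Theorem 1.1]{Jai23} it is parafree, so by \cite[Theorem B]{IIKM} it is cubulated and hyperbolic. If it is not free, then it has a one-ended free factor, and a finite-index subgroup $H$ of this factor has $H^1(H;k)\neq0$. But $\wh H\leq\wh G$ has cohomological dimension one, so all corestriction maps to $H^1(H;k)$ are surjective. This contradicts Theorem \ref{ends}. So $G$ is free, and its abelianisation determines its rank.
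\end{proof}

\section{Splittings with one-ended vertex groups}\label{geom}

From now on, $\Ga$ is a rigid cubulated hyperbolic group. By a theorem of Shepherd \cite{She}, a one-ended cubulated group has a cubulation $X$ in which all halfspaces are one-ended. Passing to the essential core \cite{CS11}, we may assume that no halfspace lies in a bounded neighbourhood of its hyperplane. We give $X$ its CAT(0) metric, and we write $\hh^*$ for the closed halfspace opposite to $\hh$.

Let $U\leq\Ga$ be torsion-free of finite index, with $U\backslash X$ special. For a hyperplane $W$ of $U\backslash X$, let $T_W$ be the tree dual to the lifts of $W$. It is a minimal $U$-tree with one orbit of edges and quasi-convex stabilisers. We call $U$ \emph{admissible} if every $T_W$ is malnormal and has one-ended vertex stabilisers, and the same is true for all finite-index subgroups of $U$.

The proof of the next result avoids a sparse family of obstacles in the boundary, in the spirit of Mackay--Sisto \cite{MS20}. Compare also Wilton's construction of one-ended subgroups \cite{Wil24}.

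\begin{prop}\label{admissible}
The group $\Ga$ has an admissible normal subgroup.
\end{prop}

\begin{proof}
Hyperplane stabilisers are separable. So, given $\rho$, there is a torsion-free normal subgroup $U$ of finite index such that $U\backslash X$ is special and distinct $U$-translates of a hyperplane are at distance at least $\rho$. Finite-index subgroups inherit this. An element of infinite order that preserves two hyperplanes has an axis in each, and parallel lines in $X$ are uniformly close. So the trees $T_W$ are malnormal for large $\rho$.

\begin{claim}\label{avoid}
For every $c$ there is $r$ with the following property. Let $\hh$ be a halfspace bounded by $W$, let $q\in W$, and let $\xi\in\partial X$ satisfy $(\xi\cdot\zeta)_q\leq c$ for all $\zeta\in\partial\hh^*$. Then $\partial W$ lies in a connected subset of $\partial\hh$ that contains no $\eta$ with $(\xi\cdot\eta)_q\geq r$.
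\end{claim}

By cocompactness we may fix $\hh$ and $q$. Then $\xi$ ranges over a relatively compact subset of $\partial X\smallsetminus\partial\hh^*$. So it suffices to find, for each $\xi\notin\partial\hh^*$, a continuum in $\partial\hh\smallsetminus\{\xi\}$ that contains $\partial W$.

The space $\partial X$ is locally connected without local cut points. Choose a connected open neighbourhood $O$ of $\xi$ that misses $\partial\hh^*$, and an open neighbourhood $O'$ with closure in $O$. As $O\smallsetminus\{\xi\}$ is connected, it contains a continuum $J$ that contains the frontier of $O'$. Since $\hh$ is one-ended, $\partial\hh$ is a continuum, so each component of $\partial\hh\smallsetminus O'$ meets that frontier. Thus $(\partial\hh\smallsetminus O')\cup J$ is as required, and the claim follows.

\smallskip
A vertex stabiliser of $T_W$ acts cocompactly on an intersection $\bigcap_i\hh_i$, where the $\hh_i^*$ are pairwise at distance at least $\rho$. Its boundary is $\bigcap_i\partial\hh_i$. A decreasing intersection of continua is a continuum, so it suffices to prove that $Z_m=\bigcap_{i\leq m}\partial\hh_i$ is connected for any $m$ of these halfspaces. We use induction on $m$, the case $m=1$ being the choice of $X$.

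Let $W_i$ bound $\hh_i$, fix $o\in W_1$, and let $q_i\in W_i$ be the point nearest to $o$. Number the halfspaces so that $q=q_m$ is the farthest of these points from $o$. For $i<m$ we have $d(q,q_i)\geq\rho$ and $d(o,q_i)\leq d(o,q)$, so $(o\cdot q_i)_q\geq\rho/2$. Moreover, $\hh_i^*$ is convex and at distance at least $\rho$ from $q$. So there is a constant $c$, depending only on $X$, such that for large $\rho$
\[(\xi\cdot\eta)_q\geq\rho/2-c\quad\text{and}\quad(\xi\cdot\zeta)_q\leq c\]
for all $\xi,\eta\in\bigcup_{i<m}\partial\hh_i^*$ and $\zeta\in\partial\hh_m^*$. If $\rho/2-c\geq r$, then Claim \ref{avoid} puts $\partial W_m$ in a connected subset of $Z_m$.

A continuous function $Z_m\to\{0,1\}$ is therefore constant on $\partial W_m=\partial\hh_m\cap\partial\hh_m^*$. So it extends continuously to $Z_{m-1}=Z_m\cup\partial\hh_m^*$, where it is constant by induction.
\end{proof}

Let $U$ be admissible. By Haglund--Wise \cite{HW08}, $U$ is a virtual retract of a right-angled Artin group $R$ whose generators are the hyperplanes $W$ of $U\backslash X$. Let $R_W\leq R$ be generated by the generators other than $W$, and let $r_W\colon R\to R_W$ be the retraction that kills $W$. Then $R$ is an HNN extension of $R_W$ with stable letter $W$. The tree $T_W$ embeds equivariantly in the Bass--Serre tree $S_W$ of this splitting.

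\begin{lem}\label{elliptic}
Let $1\neq g\in\wh U$. For each $W$, the fixed set of $g$ in $\wh T_W$ is contained in one closed edge. For some $W$ it is empty. In particular, $\wh U$ is torsion-free.
\end{lem}

\begin{proof}
The closure of an edge group is malnormal in $\wh U$, so the first assertion follows from (T2). If $g$ fixes a vertex of every $\wh T_W$, then it is conjugate into every $\wh R_W$. So it is conjugate to $r_W(g)$ for every $W$. Composing all these retractions shows that $g=1$. The last assertion follows from (T1).
\end{proof}

\section{Virtually free quotients}\label{vfree}

Fix an admissible group $U$, one of its trees $T=T_W$, and a twin $G$ of $U$. The edge groups of $T$ are infinite, and they have infinite index in the vertex groups. So we can choose a cofinal chain $U_0>U_1>\cdots$ of finite-index normal subgroups such that $U_0$ contains no edge group and all vertices of $U_0\backslash T$ have valence at least four.

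\begin{notation}
Let $V_j$ be the quotient of $U$ by the subgroup $K_j$ generated by the vertex stabilisers of $U_j$. It acts with finite stabilisers on the tree $T_j=K_j\backslash T$, and it contains the free group $F_j=\pi_1(U_j\backslash T)$ with finite index. We have $\wh U=\varprojlim\wh V_j$ and $\wh T=\varprojlim\wh T_j$.

Let $\FF_j$ be the pro-$2$ completion of $F_j$, and let $\QQ_j$ be the quotient of $\wh V_j$ by the kernel of $\wh F_j\to\FF_j$. It acts on the universal pro-$2$ cover of $U_j\backslash T$, which is a pro-$2$ tree. Lastly, put $G_j=G\cap\wh U_j$, and let $L_j$ be the image of $G_j$ in $\FF_j$.
\end{notation}

The purpose of this section is to prove the following.

\begin{thm}\label{discrete}
For every $i$, the image of $G$ in $\wh V_i$ is a conjugate of $V_i$.
\end{thm}

The actions on the trees $T_j$ need not be malnormal. The next lemma is the substitute.

\begin{lem}\label{acyl}
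For every $i$ there is $j\geq i$ with the following property. If $x\in\wh V_j$ has non-trivial image in $U/U_i$, then the fixed set of $x$ in $\wh T_j$ maps into one closed edge of $\wh T_i$. The same holds for elements $x\in\QQ_j$ of $2$-power order and the pro-$2$ trees.
\end{lem}

\begin{proof}
Fix a vertex $v$ of $T$. Consider the triples $(x,e,e')$ in which $x\in V_j$ is non-trivial in $U/U_i$, and $e,e'$ are half-edges of $T_j$ at $v$ that are fixed by $x$ and distinct in $U_i\backslash T$. These finite sets form an inverse system, whose limit is empty by Lemma \ref{elliptic}. So they are empty for some $j$, which we take to work for all vertices.

Thus two adjacent edges of $\wh T_j$ fixed by $x$ have the same image in $\wh T_i$. The fixed set is connected by (T2), and its set of edges is compact. So all its edges have the same image. The proof in the pro-$2$ case is identical.
\end{proof}

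\subsection{The pro-$2$ completion}
A priori $L_0$ could be much larger than $F_0$; for instance, it could be free of larger rank. This is where one-endedness is used.

\begin{prop}\label{smith}
The pro-$2$ completion of $L_0$ is $\FF_0$.
\end{prop}

\begin{proof}
Let $\KK$ be the kernel of the map from the pro-$2$ completion of $L_0$ onto $\FF_0$. This completion is a quotient of $\wh G_0=\wh U_0$, and $\KK$ is topologically generated by the images of the vertex stabilisers of $U_0$. Suppose that $\KK\neq1$. Then there is a class
\[a\in H^1(\KK;k)=H^1(L_0;C(\FF_0))\]
whose restriction to some vertex stabiliser $H\leq U_0$ is non-zero. We will show that $a|_H$ is a corestriction from $H\cap U_i$ for every $i$. As $H$ is one-ended and quasi-convex, this contradicts Theorem \ref{ends}.

Fix $i$, and take $j$ from Lemma \ref{acyl}. Let $\QQ$ and $M$ be the images of $\wh U_0$ and $G_0$ in $\QQ_j$. So $L_j$ is a finite-index normal subgroup of $M$. The natural map $\pi\colon\QQ\to\FF_0$ kills all finite subgroups and sends $M$ onto $L_0$. Let $B$ be a Sylow $2$-subgroup of the finite image of $H$ in $\QQ$, let $B'=\ker(B\to U/U_i)$, and put $P=B/B'$. The group $\FF_0$ acts freely on its pro-$2$ tree, so Lemma \ref{acyl} gives the following.
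\begin{itemize}
\item[$(*)$] If $x\in\QQ$ is conjugate to an element of $B\smallsetminus B'$, then the set $\{q\in\QQ: q^{-1}xq\in B\}$ has finite image under $\pi$.
\end{itemize}

It suffices to prove that the pull-back of $a$ lies in the image of the map
\begin{equation}\label{transfer}
H^1(M;C(\QQ/B'))\longrightarrow H^1(M;C(\QQ/B))
\end{equation}
given by summing over fibres. Indeed, let $H_1'\leq H_1\leq H$ be the preimages of $B'$ and $B$. Since $G_0$ is a twin of $U_0$, Shapiro's lemma gives $H^1(G_0;C(\wh U_0/\wh H_1))=H^1(H_1;k)$, and likewise for $H_1'$. Pulling back along $G_0\to M$ then shows that $a|_{H_1}$ is a corestriction from $H_1'\leq H\cap U_i$. As $|H:H_1|$ is odd, $a|_H$ is the corestriction of $a|_{H_1}$.

\begin{claim}\label{model}
The group $M$ acts on a finite-dimensional contractible simplicial complex $Z$, with stabilisers fixing their simplices pointwise, such that the following hold. For each non-cyclic maximal abelian subgroup $A\leq L_j$ there is a vertex $z_A$ with $L_j$-stabiliser $A$, and $L_j$ acts freely away from these vertices. The $z_A$ have disjoint closed stars and simply connected links.
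\end{claim}

By Proposition \ref{iikm}(a), we can build a finite-dimensional contractible $L_j$-complex by attaching free orbits of cells to the discrete set of the $z_A$. Replace it by its third power, with the diagonal action, and apply Serre's construction \cite[Section VIII.3]{Bro82}. This gives an action of $M$ on a product of $|M:L_j|$ copies. A non-trivial element of $L_j$ fixes at most one point in each factor, so the $L_j$-stabilisers are as stated. The link of $z_A$ is a join of at least three non-empty complexes, so it is simply connected. Subdividing proves the claim.

\smallskip
Let $Y$ be the complex that has, for each $M$-orbit of simplices $\sigma$ of $Z$, the profinite set of simplices $Y_\sigma=\ove{M_\sigma}\backslash\QQ$. The group $B$ acts on $Y$ on the right. We use cochains that are continuous on each $Y_\sigma$, so that
\[C^*(Y/J)=\Hom_M(C_*(Z),C(\QQ/J))\quad\text{for }J\leq B.\]
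Put $Y'=Y/B'$.

\begin{claim}\label{vanish}
We have $H^n(Y')=0$ for $n\geq2$.
\end{claim}

We have $C^*(Y)=\Hom_{L_j}(C_*(Z),C(\FF_j))$. In degrees $n\geq2$, this computes the relative cohomology of Proposition \ref{iikm}(a). So $H^n(Y)=0$ for $n\geq2$. For an involution $\tau\in B$ there is the Smith sequence
\[0\to C^*(Y/\tau,Y^\tau)\to C^*(Y)\to C^*(Y/\tau,Y^\tau)\oplus C^*(Y^\tau)\to0,\]
where the second map is given by $1+\tau$ and by restriction. It is exact because a free action of a finite group on a profinite set has a clopen fundamental domain. So $H^n(Y/\tau,Y^\tau)\oplus H^n(Y^\tau)$ embeds in $H^{n+1}(Y/\tau,Y^\tau)$ for $n\geq2$. As $Y$ is finite-dimensional, descending induction shows that these groups vanish. Hence $H^n(Y/\tau)=0$ for $n\geq2$. Repeating this along a central series of $B'$ proves the claim.

\smallskip
Let $Z^\circ$ be obtained from $Z$ by removing the open stars of those $z_A$ with $\pi(A)\neq1$. It is simply connected, and $\pi$ kills the stabiliser of each of its simplices. Let $Y^\circ\subseteq Y'$ be the corresponding subcomplex. For $\sigma$ in $Z^\circ$, the map $\pi$ induces a continuous map $Y'_\sigma\to\FF_0$. Let $\Sigma\subseteq Y'$ be the subcomplex on which $P$ does not act freely. Thus $\ove{M_\sigma}qB'$ lies in $\Sigma$ if and only if $\ove{M_\sigma}$ meets $q(B\smallsetminus B')q^{-1}$.

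\begin{claim}\label{singular}
The subcomplex $\Sigma$ lies in $Y^\circ$, and each $\Sigma\cap Y'_\sigma$ has finite image in $\FF_0$. The $kP$-module $H^n(Y^\circ)$ is free for $n\geq2$.
\end{claim}

Suppose that $\pi(A)\neq1$, so that $\pi$ is injective on $\ove A\cong\Z_2$. Let $x$ lie in the closure of the stabiliser of $z_A$ and be conjugate into $B\smallsetminus B'$. Then $x$ normalises $\ove A$ and $\pi(x)=1$, so $x$ centralises $\ove A$. The non-empty set in $(*)$ is then invariant under $\ove A$, which is impossible. This shows that $\Sigma\subseteq Y^\circ$.

For $\sigma$ in $Z^\circ$, the group $\ove{M_\sigma}$ is finite or virtually $\Z_2$. So it has finitely many conjugacy classes of torsion elements. As it is killed by $\pi$, the second assertion follows from $(*)$.

Finally, $P$ acts freely on the profinite set of vertices of $Y'$ outside $Y^\circ$. Every simplex outside $Y^\circ$ contains exactly one of these vertices. So a clopen fundamental domain splits $C^*(Y',Y^\circ)$ into subcomplexes that are freely permuted by $P$. By Claim \ref{vanish}, $H^n(Y^\circ)\cong H^{n+1}(Y',Y^\circ)$ for $n\geq2$. This proves the claim.

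\smallskip
We now represent $a$ on $Y^\circ$. The group $L_0$ acts freely on the set $\FF_0$. So there is a function $\beta\colon\FF_0\to k$, not necessarily continuous, such that $a$ is represented by $g\mapsto g\beta-\beta\in C(\FF_0)$. Choose an $M$-equivariant map $f$ from the vertices of $Z^\circ$ to $L_0$. The discontinuous $0$-cochain $z\mapsto(f(z)\beta)\circ\pi$ has a continuous coboundary. This coboundary is a $P$-invariant cocycle $\alpha\in C^1(Y^\circ)$. By Claim \ref{singular}, the $0$-cochain itself is continuous on $\Sigma$. So $\alpha|_\Sigma$ is the coboundary of a $P$-invariant cochain.

The relative complex $C^*(Y^\circ,\Sigma)$ is a bounded complex of free $kP$-modules. So restriction to $\Sigma$ is an isomorphism on the Tate hypercohomology of $P$, and the Tate class of $\alpha$ vanishes. Let $\cC=(C^0(Y^\circ)\to Z^1(Y^\circ))$ be the truncated complex. By Claim \ref{singular}, the inclusion $\cC\to C^*(Y^\circ)$ is also an isomorphism on Tate hypercohomology. Since $\cC$ vanishes above degree one, the norm $\nu=\sum_{p\in P}p$ gives an exact sequence
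\[H^1(\cC)_P\xrightarrow{\ \nu\ }\mathbb H^1(P;\cC)\longrightarrow\wh{\mathbb H}^1(P;\cC).\]
Moreover $H^1(\cC^P)$ embeds in $\mathbb H^1(P;\cC)$. Hence $\alpha=\nu b+d\gamma$ for a cocycle $b\in C^1(Y^\circ)$ and a $P$-invariant $\gamma\in C^0(Y^\circ)$.

As $Z^\circ$ is simply connected, an equivariant $1$-cocycle on it defines a class in the cohomology of $M$, by summing along a path from $z$ to $gz$. The class defined by $\alpha$ is the pull-back of $a$. The class defined by $b$ is a preimage of it under \eqref{transfer}.
\end{proof}

\subsection{The profinite completion}

\begin{prop}\label{free}
The image of $G$ in $\wh V_j$ is a virtually free twin of $V_j$.
\end{prop}

\begin{proof}
The chain can start at any of its terms. So it suffices to treat $j=0$, and Proposition \ref{smith} applies to every $L_j$. By Proposition \ref{iikm}(b), $L_j$ is cubulated and hyperbolic, and $H_*(L_j;\Q_2)\cong H_*(U_j\backslash T;\Q_2)$ as $U/U_j$-modules.

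Let $\Phi$ be the quotient of $L_0$ by a characteristic subgroup of finite index. It is also a quotient $U_0/U'$, with $U'\unlhd U$. Choose $j$ with $U_j\leq U'$. Let $M$ be the image of $G_0$ in $\QQ_j$, and let $M'=\ker(M\to\Phi)$. Let $Z$ be a subdivided contractible Rips complex of the hyperbolic group $M$. Taking coinvariants in the isomorphism above gives
\[\chi(M\backslash Z)=\chi(U_0\backslash T)\quad\text{and}\quad\chi(M'\backslash Z)=\chi(U'\backslash T).\]
The finite subgroups of $M$ die in $L_0$, so $\Phi$ acts freely on $M'\backslash Z$. Hence $\chi(U'\backslash T)=|\Phi|\,\chi(U_0\backslash T)$.

Let $U_0\backslash T$ have $n_0$ vertices and $n_1$ edges, so that $n_0\leq n_1/2$. The images in $\Phi$ of the edge groups of $U_0$ have a common order $m$, since $U$ is transitive on edges. Let $m_v$ be the orders of the images of the vertex groups. Our equation reads
\[\sum_v\frac1{m_v}-\frac{n_1}m=n_0-n_1\leq-\frac{n_1}2.\]
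This forces $m=1$, and then $m_v=1$ for all $v$. As $\Phi$ was arbitrary, the map $\wh U_0\to\wh L_0$ factors through $\wh F_0$.

Let $L'\leq L_0$ have index $n$. Then $b_1(L';k)\leq1-n\chi(F_0)$, while $\chi(L')=n\chi(F_0)$. Since $L_0$ has cohomological dimension at most two, $H^2(L';k)=0$.

Suppose that $L_0$ has a one-ended free factor, and let $H$ be a finite-index subgroup of it with $H^1(H;k)\neq0$. All finite-index subgroups of $H$ have $H^2(-;k)=0$. By right exactness, $H^2(H;-)$ vanishes on all finite $kH$-modules. So all corestriction maps to $H^1(H;k)$ are surjective, contradicting Theorem \ref{ends}.

Hence $L_0$ is free, of the same rank as $F_0$. By the Hopf property, $\wh F_0\to\wh L_0$ is an isomorphism. So the image of $G_0$ in $\wh F_0$ is a free twin of $F_0$, and the statement follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{discrete}]
Take $j$ from Lemma \ref{acyl}, and let $V'$ be the image of $G$ in $\wh V_j$. By Proposition \ref{free}, $V'$ acts minimally on a tree $T'$ with finite stabilisers, and $\wh V_j=\wh{V'}$ acts on $\wh{T'}$.

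By (T1), there is a $V_j$-equivariant map from the vertices of $T_j$ to those of $\wh{T'}$. By (T2), the geodesic between the images of the ends of an edge $e$ is fixed by the stabiliser $E$ of $e$. The $\wh V_j$-translates of this geodesic form an invariant profinite subtree. This subtree meets every orbit of edges. Otherwise $\wh{V'}$ would fix a vertex in the completion of a non-trivial one-edge splitting of $V'$, whose vertex groups are proper and separable. So every edge stabiliser of $T'$ contains a conjugate of $E$, and has non-trivial image in $U/U_i$.

Now use (T1) to map the vertices of $T'$ equivariantly to $\wh T_j$, and then project to $\wh T_i$. By Lemma \ref{acyl}, adjacent vertices go to vertices at distance at most one. So $G$ preserves a path component of $\wh T_i$. Such a component is a translate $gT_i$, and its stabiliser is $gV_ig^{-1}$. The image of $G$ is finitely generated and dense in this LERF group, so it is the whole group.
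\end{proof}

The algebraic intersection number with $W$ defines a homomorphism $\alpha_W\colon\wh U\to\wh\Z$ that factors through $\wh V_0$. So we obtain the following.

\begin{cor}\label{integral}
Let $U$ be admissible and let $G$ be a twin of $U$. Then $\alpha_W(G)\subseteq\Z$ for every hyperplane $W$ of $U\backslash X$.
\end{cor}

\section{From virtually free quotients to trees}\label{limit}

We keep the admissible group $U$ and its twin $G$. We know that $G$ preserves a path component of each $\wh T_i$, and we want the same for $\wh T$.

\begin{lem}\label{nosplit}
The group $G$ does not split over a soluble subgroup.
\end{lem}

\begin{proof}
Let $1\neq z\in G$. By Lemma \ref{elliptic} and (T1), there are a hyperplane $W$ and an index $j$ such that $z$ has infinite order in the corresponding $\wh V_j$.

We first check that an abelian subgroup $C\leq G$ containing $z$ embeds in $\wh V_j$. By Theorem \ref{discrete}, its image in $\wh V_{j'}$ is virtually infinite cyclic for all $j'\geq j$. So an element $y\in C$ that dies in $\wh V_j$ has finite order in every $\wh V_{j'}$, and hence fixes a vertex of $\wh T_W$. If $y\neq1$, then it fixes at most two vertices, and $z$ permutes them. This contradicts the choice of $j$. So abelian subgroups of $G$ are cyclic. They are also separable: the closure of $C$ in $G$ is abelian, so it embeds in a virtually free quotient of $G$. Since $G$ is torsion-free, its soluble subgroups are cyclic too.

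Suppose that $G$ splits over a cyclic or trivial subgroup $C$. Choose $z\neq1$ in $C$ or, if $C=1$, in an adjacent vertex group. Take $W$ and $j$ as above. A power of $z$ is non-zero in the abelianisation of some open normal subgroup of $\wh F_j$. The first cohomology of a finite graph is generated by the classes dual to its edges. So, for every deep enough $U'\unlhd U$, there are a power $z'\in G'=G\cap\wh{U'}$ of $z$ and a hyperplane $W'$ of $U'\backslash X$ with $\alpha_{W'}(z')\neq0$.

As $C$ is separable, we may take $U'$ so deep that the graph of the induced splitting of $G'$ has no leaves. This graph is edge-transitive, so no edge separates it. Hence $G'$ is an HNN extension, with stable letter $t$, whose base group contains $z'$ and whose edge group is centralised by $z'$.

For $\lambda\in\wh\Z$, the map that fixes the base group and sends $t$ to $tz'^\lambda$ extends to an automorphism $\theta_\lambda$ of $\wh{G'}=\wh{U'}$. So $\theta_\lambda(G')$ is a twin of $U'$. By Corollary \ref{integral}, $\alpha_{W'}(t)+\lambda\alpha_{W'}(z')\in\Z$ for all $\lambda\in\wh\Z$. This is absurd.
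\end{proof}

\begin{prop}\label{component}
For every $W$, the group $G$ preserves a unique path component $\cC_W$ of $\wh T_W$. Some $1\neq g\in G$ has a non-empty fixed set contained in $\cC_W$.
\end{prop}

\begin{proof}
Let $\mathcal S$ be a finite generating set of $G$. Put $d_i=\min_x\max_{s\in\mathcal S}d(x,sx)$, where $x$ ranges over the vertices of $\wh T_i$. These numbers are finite by Theorem \ref{discrete}, and they are non-decreasing.

Suppose that $d_i\to\infty$. For each $i$, take $j$ from Lemma \ref{acyl} and a $G$-invariant path component $\cC$ of $\wh T_j$. A \emph{cluster} is a maximal subtree of $\cC$ whose edges all have the same image in $\wh T_i$. Distinct clusters share at most one vertex. Let $D_i$ be the bipartite $G$-tree that joins each vertex of $\cC$ to the clusters containing it. Each cluster maps to a single edge of $\wh T_i$, so the displacement of $\mathcal S$ on $D_i$ is at least $2d_i-2$.

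An element that fixes a segment of length six in $D_i$ fixes two adjacent edges of $\cC$ with different images in $\wh T_i$. By Lemma \ref{acyl}, it lies in $\wh U_i$. So Proposition \ref{rips}(a) applies to the trees $D_i$, contradicting Lemma \ref{nosplit}.

Hence $(d_i)$ is bounded by some $d$. The condition $d(x,sx)\leq d$ is closed, so by compactness some vertex of $\wh T_W$ satisfies it for all $s\in\mathcal S$. Its path component $\cC_W$ is invariant. By Lemma \ref{nosplit}, $G$ is not free, so some $1\neq g\in G$ fixes a vertex of $\cC_W$. Its whole fixed set lies in $\cC_W$ by Lemma \ref{elliptic}. By (T3), every $g$-invariant path component meets this fixed set, which proves uniqueness.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainsec}

It remains to find one conjugating element that works for all hyperplanes. We do this inside the right-angled Artin group $R$ of Section \ref{geom}.

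Let $\Pi_W\leq\wh R$ be the stabiliser of the path component of $\wh S_W$ that contains $S_W$. As an abstract group, it is generated by $R$ and $\wh R_W$. So it is mapped into itself by every retraction of $\wh R$ that kills a set of standard generators. Similarly, let $\Pi_W^U\leq\wh U$ be the stabiliser of the path component of $\wh T_W$ that contains $T_W$. It is generated by $U$ and the closures of the vertex groups, so $\Pi_W^U\leq\Pi_W$.

\begin{lem}\label{convex}
For any hyperplanes $W$ and $W'$, each of the sets $\Pi_W\cdot S_{W'}\subseteq\wh S_{W'}$ and $\Pi_W^U\cdot T_{W'}\subseteq\wh T_{W'}$ contains the geodesic between any two of its vertices.
\end{lem}

\begin{proof}
Let $o$ be a vertex of the discrete tree. We have $[o,gho]\subseteq[o,go]\cup g[o,ho]$. So it suffices to consider $[o,go]$, where $g$ lies in the closure of one of the finitely generated vertex groups $J$ above. The convex hull of $Jo$ is $J\cdot Y$ for a finite subtree $Y$. Its closure $\ove J\cdot Y$ is a profinite subtree that contains $o$ and $go$.
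\end{proof}

\begin{lem}\label{intersection}
We have $\bigcap_W\Pi_W=R$.
\end{lem}

\begin{proof}
We prove this for all right-angled Artin groups, by induction on the number of generators. Let $g$ lie in the intersection, and fix a generator $s$. Let $E\leq R_s$ be generated by the other generators that commute with $s$, and let $r_E$ be the retraction onto $E$. As $g\in\Pi_s$, there is a reduced expression $g=g_0s^{\epsilon_1}g_1\cdots s^{\epsilon_n}g_n$ with $g_i\in\wh R_s$ and $\epsilon_i=\pm1$. Put $h_i=g_0\cdots g_{i-1}$ and $h_i'=h_i\,r_E(h_i)^{-1}$. Then
\[g=(h_1's^{\epsilon_1}h_1'^{-1})\cdots(h_n's^{\epsilon_n}h_n'^{-1})\,r_s(g).\]
Let $o\in S_s$ be the vertex fixed by $R_s$. The $i$-th edge of $[o,go]$ is a coset $p_i\wh E$ with $r_s(p_i)=h_i$. Let $W\neq s$. By Lemma \ref{convex}, $p_i\in p\wh E$ for some $p\in\Pi_W$. Hence $h_i'=r_s(p)\,r_E(p)^{-1}\in\Pi_W$.

So the elements $h_i'$ and $r_s(g)$ lie in $\wh R_s\cap\Pi_W=r_s(\Pi_W)$ for all $W\neq s$. This is the analogue of $\Pi_W$ for the group $R_s$. By induction these elements lie in $R_s$, and so $g\in R$.
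\end{proof}

\begin{prop}\label{conjugate}
Let $U$ be admissible and let $G$ be a twin of $U$. Then $G\leq uUu^{-1}$ for some $u\in\wh U$, and the coset $uU$ is unique.
\end{prop}

\begin{proof}
For each $W$, choose $y_W\in\wh U$ with $y_WT_W\subseteq\cC_W$. Then $G\leq y_W\Pi_W^Uy_W^{-1}$. The group $G$ preserves the path component of $\wh S_W$ that contains $y_WS_W$. It fixes no vertex there, since it is dense in $\wh U$ and $U$ contains hyperbolic elements. Let $\mathcal M_W$ be its minimal invariant subtree in that component.

\begin{claim}\label{pairs}
For all $W$ and $W'$, we have $\mathcal M_{W'}\subseteq y_W\Pi_W\cdot S_{W'}$.
\end{claim}

The set $y_W\Pi_W^U\cdot T_{W'}$ is $G$-invariant. By Lemma \ref{convex} and (T3), it contains a fixed vertex of the element given by Proposition \ref{component} for $W'$. So it meets $\cC_{W'}$. Therefore $y_W\Pi_W\cdot S_{W'}$ meets the path component of $\mathcal M_{W'}$. By Lemma \ref{convex}, the intersection is a $G$-invariant subtree, and the claim follows.

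\smallskip
We show, one hyperplane at a time, that the cosets $y_W\Pi_W$ have a common element. Suppose that $y\in y_W\Pi_W$ for all $W$ in some set $\mathcal W$, and let $W'\notin\mathcal W$. Write a vertex of $\mathcal M_{W'}$ as $yh\wh R_{W'}$, with $r_{W'}(h)=1$. Then $yh\in y_{W'}\Pi_{W'}$. For $W\in\mathcal W$, Claim \ref{pairs} gives $h\in p\wh R_{W'}$ for some $p\in\Pi_W$. So $h=p\,r_{W'}(p)^{-1}\in\Pi_W$, and $yh$ works for $\mathcal W\cup\{W'\}$.

Let $y$ be a common element. By Lemma \ref{intersection}, $y^{-1}Gy\leq R$. Let $r\colon R'\to U$ be a retraction from a finite-index subgroup of $R$. After multiplying $y$ on the right by an element of $R$, we have $y\in\wh{R'}$. Then $y^{-1}Gy\leq R\cap\wh{R'}=R'$. Applying $\wh r$, we obtain $u^{-1}Gu\leq U$ for $u=\wh r(y)$.

For uniqueness, suppose that $G\leq U\cap uUu^{-1}$. By Proposition \ref{component}, $T_W$ and $uT_W$ lie in the same path component for every $W$. So $u\in\wh U\cap\bigcap_W\Pi_W=\wh U\cap R=U$.
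\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Identify $G$ with the twin $\phi(G)$ of $\Ga$. Let $U\unlhd\Ga$ be admissible, as in Proposition \ref{admissible}, and put $G_U=G\cap\wh U$. By Proposition \ref{conjugate}, we may conjugate $G$ so that $G_U\leq U$.

Let $g\in\wh\Ga$ satisfy $G_U\leq g\Ga g^{-1}$, and write $g=u\gamma$ with $u\in\wh U$ and $\gamma\in\Ga$. Then $G_U\leq g\Ga g^{-1}\cap\wh U=uUu^{-1}$. So $u\in U$ and $g\in\Ga$. This applies to every $g\in G$, since $G$ normalises $G_U$. Hence $G\leq\Ga$. It also proves the uniqueness of the coset.
\end{proof}

\section{Applications to profinite rigidity}\label{appsec}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{main}, we may regard $G$ as a Grothendieck subgroup of $\Ga$. Part (i) holds because $\Ga$ is countable and virtually compact special. Part (ii) holds because $G$ is finitely generated and dense.

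For (iii), apply Lemma \ref{nosplit} to the twins $G\cap\wh U$ of all admissible subgroups $U$. This shows that $G$ is rigid. So Theorem \ref{main} also applies with the roles of $G$ and $\Ga$ exchanged, and $G\leq\Ga\leq gGg^{-1}$ for some $g\in\wh G$. The uniqueness statement, for the identity of $\wh G$, gives $g\in G$. So $G=\Ga$. Taking $G=\Ga$ shows that $\Out(\Ga)\to\Out(\wh\Ga)$ is surjective. It is injective because, by uniqueness, $\Ga$ is its own normaliser in $\wh\Ga$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{random}]
By Theorem \ref{main}, we may assume that $G\leq\Ga$. By Corollary \ref{cor}(iii), it suffices to show that $G$ is hyperbolic and virtually compact special. Let $U\leq\Ga$ be a torsion-free finite-index subgroup that acts specially on the given cube complex, and let $T_W$ be the trees dual to its hyperplanes. The group $G'=G\cap U$ is a finitely presented subgroup of a hyperbolic group of cohomological dimension two. So it is hyperbolic, by Gersten's theorem \cite{Ger96}.

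Since $G'$ is finitely presented, it acts cocompactly on a tree $T_W'$ with finitely generated stabilisers that has an equivariant morphism to $T_W$ \cite[Theorem VI.4.4]{DD}. The edge groups of $T_W'$ are finitely generated subgroups of quasi-convex free subgroups of $U$. So they are undistorted in $U$, and hence in $G'$. Splitting along the trees $T_W'$ in turn gives a quasi-convex hierarchy of $G'$. Its terminal groups fix a vertex in every $T_W$, so they are trivial. By \cite[Theorem 13.3]{Wis21}, $G'$ is virtually compact special.

It remains to check the examples. Both $C'(1/6)$ groups \cite{Wis04} and random groups at density less than $1/6$ \cite{OW11} are hyperbolic, of virtual cohomological dimension at most two. They are cubulated by walls that are trees, so the hyperplane stabilisers are virtually free. Random groups are rigid because their boundary is the Menger curve \cite{DGP11}.
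\end{proof}

\begin{remark}\label{sharp}
Finite presentability is needed in Theorem \ref{random}, and the inclusion in Theorem \ref{main} can be proper. Let $Q$ be an infinite finitely presented group with no non-trivial finite quotients and with $H_2(Q;\Z)=0$, such as Higman's group. The Rips construction gives a torsion-free $C'(1/6)$ group $\Ga$ with a finitely generated non-cyclic normal subgroup $N$ such that $\Ga/N\cong Q$. As in Bridson--Grunewald \cite{BG04}, the conditions on $Q$ make $N$ a Grothendieck subgroup.

The group $\Ga$ is rigid. Indeed, suppose that a finite-index subgroup $\Ga'$ splits over a cyclic or trivial group $C$. Then $N\cap\Ga'$ acts cocompactly on the Bass--Serre tree. So the image of $C$ has finite index in $Q$, which is absurd. By Corollary \ref{cor}(iii), $N$ is not isomorphic to $\Ga$.
\end{remark}

\end{document}
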